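\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\vep}{\varepsilon}

\title[Three-dimensional matrix field theories]{Three-dimensional matrix field theories at arbitrary coupling and at low temperature}
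\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study renormalized Euclidean field theories of several $N\times N$ matrices on $\R^3$, with a quartic interaction in the 't Hooft scaling. Under a trapping condition, we prove that the smeared fields are bounded in operator norm uniformly in $N$ and in both cutoffs, for every value of the coupling constants and of the masses. Their limit points as $N\to\infty$ are bounded operator-valued fields, which are never semicircular. We then prove spontaneous breaking of a continuous symmetry below a temperature which does not depend on $N$. In the $U(N)\times U(N)$ model the order parameter is close to a multiple of a unitary matrix. In the Hermitian model with a heavier trace component, its spectrum splits into two clusters of nearly equal size.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

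Since the work of 't Hooft \cite{tH1} and of Br\'ezin, Itzykson, Parisi and Zuber \cite{BIPZ}, a quantum field with values in $N\times N$ matrices is expected to be described at large $N$ by an operator-valued field, called the master field. The basic scalar examples are the formal measures
\begin{equation}\label{formal}
\exp\Big\{-N\int_{\R^d}\Tr\Big(\frac12\sum_{i=1}^\ell\big(|\nabla\phi_i|^2+a\phi_i^2\big)+W(\phi_1,\dots,\phi_\ell)\Big)dx\Big\}\,d\phi ,
\end{equation}
where the $\phi_i(x)$ are Hermitian and $W$ is a quartic polynomial. For $d=3$ they include the Hermitian model, whose large $N$ critical behavior is discussed in \cite{Fe}, and the single-trace $U(N)\times U(N)$ model, which belongs to the family used by Pisarski and Wilczek \cite{PW} to describe the chiral transition. Two questions precede any study of critical behavior. Does the renormalized theory stay bounded as $N\to\infty$ when the coupling is not small? Does it have an ordered phase in a range of parameters independent of $N$? This article answers both positively.

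For $d=0$, \eqref{formal} is a matrix integral, and small perturbations of the Gaussian case are well understood \cite{GM1,Ri}. Guionnet and Maurel-Segala \cite{GM2} found a way to dispense with smallness and convexity. They pair the gradient of the potential with high powers of the matrices. If this pairing is coercive, a property which they call trapping, a change of variables bounds the operator norms uniformly in $N$. Further changes of variables then locate the spectrum at low temperature.

For $d=3$ the mass $a$ must diverge to $-\infty$ when the ultraviolet cutoff is removed. The scalar theory was constructed in \cite{GJ,FO}, and more recently by stochastic methods, see for instance \cite{BG,GH,MW}. Fr\"ohlich, Simon and Spencer \cite{FSS} proved a phase transition for the scalar model and for vector models with a small fixed number of components, see also \cite{CGW}. These works do not give estimates uniform in the number of components. The closest uniform result we know concerns the $O(N)$ vector model on the three-dimensional torus. Shen, Zhu and Zhu \cite{SZZ} proved its tightness at all couplings and its convergence to a Gaussian field at weak coupling. They list infinite volume and phase transitions at large $N$ as open directions. See \cite{DS} for recent progress on the vector model in the plane.

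Matrix fields differ from vector fields in that all planar diagrams survive in the limit. The sum of these diagrams was constructed for massive theories at small coupling in \cite{tH2}. Chandra, Hairer and Peev \cite{CHP} solved locally in time the $\Phi^4_3$ equation driven by a semicircular noise, which formally corresponds to $N=\infty$. The master field of two-dimensional Yang--Mills theory is known at all couplings \cite{Le}, thanks to the solvability of that model. We know of no earlier bound on \eqref{formal} in dimension three which is uniform in $N$ outside of the perturbative regime.

Our starting point is the idea of \cite{GM2}. It cannot be applied to the bare potential, whose trapping constants blow up with the counterterms. We apply it to the effective potential at an intermediate scale, chosen according to the moment that we want to bound. At that scale the effective force is the cubic force up to a relatively small error in operator norm, and trapping improves the bound from which we started. At low temperature we use a second change of variables, which inserts a droplet of bounded rank.

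Several other tools are borrowed. We control the non-zero Fourier modes by the infrared bound of \cite{FSS}. Its use to compare an order parameter with the minimizers of a mean-field energy appears in \cite{BC}. The stochastic form of Polchinski's equation \cite{Po} is surveyed in \cite{BBD}. The splitting of the force into an explicit part and a remainder which solves a backward equation is taken from Gubinelli and Meyer \cite{GuM}, who treat the sine-Gordon model. Choosing the scale according to the size of the field is an idea of \cite{MW}, see also \cite{DGR}.

As in \cite{GM2}, our general results concern limit points. We do not prove their uniqueness, their invariance under rotations of $\R^3$, or the concentration of traces.

\section{Notations and main results}

Let $\cH$ be the space of $\ell$-tuples of $N\times N$ Hermitian matrices, and let $\tr=N^{-1}\Tr$. We equip $\cH$ with
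$$\langle X,X'\rangle=N\sum_i\Tr X_iX_i',\qquad \|X\|=\max_i\|X_i\|_{\rm op}.$$
The standard Gaussian vector of $\cH$ is a tuple of independent GUE matrices. We fix an orthonormal basis $(e_\alpha)$ of $\cH$ and denote by $\partial_\alpha$ the derivative along $e_\alpha$. For a random matrix or tuple we set $\|X\|_p=(\E\|X\|^p)^{1/p}$.

Let $W$ be a self-adjoint non-commutative polynomial in $\ell$ variables, homogeneous of degree four. The gradient of $v(X)=N\Tr W(X)$ is $w=(\cD_1W,\dots,\cD_\ell W)$, where $\cD_i$ is the cyclic derivative. The following is a quartic version of the trapping condition of \cite{GM2}.

\begin{definition}
We say that $W$ is {\bf strongly trapping} if there is $\lambda>0$ such that, for all integers $k\ge0$, $N\ge1$ and all $X\in\cH$,
\begin{equation}\label{trap}
\sum_i\Tr\big(X_i^{2k+1}\cD_iW(X)\big)\ge\lambda\sum_i\Tr X_i^{2k+4}.
\end{equation}
\end{definition}

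We assume this throughout. Every positive multiple of $W$ is then strongly trapping, so the size of the coupling is not restricted.

\begin{example}\label{ex}
If $\lambda_i>0$ and $\mu_{ij},\nu_{ij}\ge0$, the polynomial
$$\sum_i\lambda_iX_i^4+\sum_{i<j}\big(\mu_{ij}X_iX_j^2X_i-\nu_{ij}[X_i,X_j]^2\big)$$
is strongly trapping, see Section \ref{appalg}.
\end{example}

We regularize on the torus $\Lambda=(\vep\Z/L\Z)^3$, where $\vep\le1/4$, $L/\vep$ is an even integer and $L^3\ge N$. We write $\int dx=\vep^3\sum_{x\in\Lambda}$. A field is a map $\phi:\Lambda\to\cH$, and we put
$$(\phi,\phi')=\int\langle\phi(x),\phi'(x)\rangle dx,\qquad \phi(f)=\int f(x)\phi(x)dx,\qquad\bar\phi=L^{-3}\int\phi(x)dx.$$
Let $\nabla_j$ and $\Delta$ be the lattice derivatives and Laplacian. Let $\cL=1-\Delta$, and let $G(x-y)$ be the kernel of $\cL^{-1}$. The two divergent constants of the theory are $c_0=G(0)$ and $b=\int G(x)^3dx$. They multiply the symmetric linear maps $\sT,\sS$ of $\cH$ defined by
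$$\sT X=\frac12\sum_\alpha\partial_\alpha^2w(X),\qquad
\langle X,\sS X'\rangle=\frac16\sum_{\alpha_1,\alpha_2,\alpha_3}\partial_{\alpha_1\alpha_2\alpha_3}v(X)\,\partial_{\alpha_1\alpha_2\alpha_3}v(X').$$
For $N=\ell=1$ and $W=X^4/4$ these are the usual factors $3$ and $6$.

The finite part of the mass is an arbitrary symmetric linear map $\sA$ of $\cH$, with no condition on its sign. We let $m\ge1$ be such that $\|\sA X\|\le m^2\|X\|$ for all $X$. Our model is the probability measure
$$d\Q^N_{\vep,L}(\phi)\propto e^{-\frac12(\phi,\cL\phi)-V(\phi)}d\phi,$$
where
$$V(\phi)=\int v(\phi(x))dx+\frac12\big(\phi,(\sA-c_0\sT+b\sS)\phi\big).$$
For $f:\Lambda\to\R$, let $\|f\|_{-1}^2=\int f_0(-\Delta)^{-1}f_0$, where $f_0$ is $f$ minus its average.

\begin{theorem}\label{thbound}
There is a constant $C$, depending only on $W$, such that for all $N,\vep,L,\sA$ as above, all $p\ge2N$ and all $f$,
\begin{equation}\label{main}
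\|\phi(f)\|_p\le C\Big(m+\frac pN\Big)\Big|\int f\Big|+C\sqrt{\frac pN}\,\|f\|_{-1}.
\end{equation}
\end{theorem}

By Markov's inequality, $\|\phi(f)\|$ is therefore bounded independently of $N$ outside of an event of probability $e^{-2N}$. To remove the cutoffs we extend $\phi$ periodically and view it as a tempered distribution. On $\R^3$, $\|f\|_{-1}$ denotes the norm of $\dot H^{-1}$. When $N$ varies, we keep $W$ and $m$ fixed.

\begin{corollary}\label{corlim}
\begin{enumerate}
\item For each $N$, the measures $\Q^N_{\vep,L}$ are tight on $\mathcal S'(\R^3;\cH)$. Every limit point $\Q^N$, as $\vep\to0$ and $L\to\infty$, is translation invariant and satisfies \eqref{main}.
\item From any sequence of such measures with $N\to\infty$, one can extract a subsequence along which
$$\E\tr\big(\phi_{i_1}(f_1)\cdots\phi_{i_n}(f_n)\big)\to\tau\big(\Phi_{i_1}(f_1)\cdots\Phi_{i_n}(f_n)\big)$$
for all real Schwartz functions $f_j$. Here $\tau$ is a faithful tracial state on a von Neumann algebra, and the $\Phi_i(f)$ are self-adjoint operators with $\|\Phi_i(f)\|\le C(m|\int f|+\|f\|_{-1})$.
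\item Let $\int f=1$ and $f_r=r^{-3}f(\cdot/r)$. As $r\to\infty$, $\phi(f_r)$ converges in every $L^p(\Q^N)$ to a translation invariant random tuple $\phi_\infty$, whose law is the limit of the laws of $\bar\phi$. Likewise $\Phi(f_r)$ converges in norm to a tuple $\Phi_\infty$, whose moments are the limits of those of $\phi_\infty$ under $\E\tr$.
\end{enumerate}
\end{corollary}

We call $\Phi$ a master field and $\phi_\infty$ the order parameter. The interaction survives all these limits.

\begin{theorem}\label{thnontriv}
There are a Schwartz function $f$ and $c>0$, depending only on $W$ and $m$, such that every master field satisfies $\tau(\Phi_1(f))=0$ and
$$\tau(\Phi_1(f)^4)-2\tau(\Phi_1(f)^2)^2\le-c .$$
In particular $\Phi$ is not a semicircular family.
\end{theorem}

We next take $\sA=\beta^2\sA_0$, where $\|\sA_0X\|\le m_0^2\|X\|$ and $m_0\ge1$ is fixed. The substitution $\phi(x)=\beta\psi(\beta x)$ puts a factor $\beta$ in front of the classical action, so $\beta$ is an inverse temperature. The classical energy of a constant field $A\in\cH$ is
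$$\cE(A)=\Tr W(A)+\frac12\sum_i\Tr A_i(\sA_0A)_i .$$
For $\eta\in(0,1)$, let $\mathcal B_\eta$ be the set of $B\in\cH$ whose components have rank and norm at most $1/\eta$.

\begin{theorem}\label{thlow}
There is $K=K(W,m_0)$ with the following property. For every $\eta\in(0,1)$ there are $\beta_0,c>0$, depending only on $W,m_0,\eta$, such that if $\beta\ge\beta_0$ and $\vep\le1/\beta$, then for every $N$ the tuple $A=\bar\phi/\beta$ satisfies
\begin{equation}\label{stable}
\|A\|\le K\qquad\mbox{and}\qquad\cE(A+B)\ge\cE(A)-\eta\quad\mbox{for all }B\in\mathcal B_\eta
\end{equation}
with $\Q^N_{\vep,L}$-probability at least $1-e^{-cN\beta}$. The same holds for $A=\phi_\infty/\beta$ under $\Q^N$.
\end{theorem}

The energy $\cE$ is of order $N$, whereas the error in \eqref{stable} is $\eta$. The theorem therefore constrains every single eigenvalue. We apply it to two models.

In the {\bf complex model}, $\ell=2$ and we identify $(X_1,X_2)$ with the complex matrix $X=X_1+iX_2$. We take $\Tr W=\frac14\Tr(X^*X)^2$ and $\sA_0X=-X$. The measure is invariant under $\phi\mapsto u_1\phi u_2^*$ for $(u_1,u_2)\in U(N)\times U(N)$.

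\begin{theorem}\label{thcomplex}
For every $\eta\in(0,1/2)$ there are $\beta_0,c>0$ such that, in the complex model, for all $\beta\ge\beta_0$ and $N\ge1$,
$$\Q^N\big(\|\beta^{-2}\phi_\infty^*\phi_\infty-I\|\le\eta\big)\ge1-e^{-cN\beta}.$$
Moreover, every master field satisfies $\|\beta^{-2}\Phi_\infty^*\Phi_\infty-1\|\le\eta$.
\end{theorem}

In the {\bf Hermitian model}, $\ell=1$ and $W=X^4/4$. The symmetry is conjugation by $U(N)$. Here $\sT X=2X+\tr(X)I$, so the trace and the traceless part of $\phi$ are renormalized differently and there are two mass parameters. We take $\sA_0X=-X+\gamma\tr(X)I$.

\begin{theorem}\label{thherm}
For every $\gamma>0$ and $\eta\in(0,1/2)$ there are $\beta_0,N_0,c>0$ such that, in the Hermitian model, for all $\beta\ge\beta_0$ and $N\ge N_0$, the following holds with $\Q^N$-probability at least $1-e^{-cN\beta}$. The spectrum of $\phi_\infty/\beta$ is contained in
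$$[-1-\eta,-1+\eta]\cup[1-\eta,1+\eta],$$
and the number $k$ of positive eigenvalues satisfies $|k/N-1/2|\le\eta$. For every master field, the spectrum of $\Phi_\infty/\beta$ lies in the same set and each interval has mass $1/2$.
\end{theorem}

\begin{remark}
The order parameter is constant in almost every translation-ergodic component of $\Q^N$, and any symmetry of the component must fix it. Hence, in components of total weight at least $1-e^{-cN\beta}$, the symmetry is spontaneously broken. Up to conjugation, the unbroken group is contained in the diagonal $U(N)$ for the complex model, by uniqueness of the polar decomposition. It is contained in $U(k)\times U(N-k)$ for the Hermitian model. These are the groups predicted by the classical analysis \cite{Li}. We do not prove that they are entirely unbroken.
\end{remark}

Section \ref{secforce} estimates the effective force. Theorem \ref{thbound}, Corollary \ref{corlim} and Theorem \ref{thnontriv} are proved in Section \ref{sectight}. Theorem \ref{thlow} is proved in Section \ref{seclow}, and the two models are treated in Section \ref{secmodels}. Unless stated otherwise, $C$ depends only on $W$ and may change from line to line.

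\section{The effective force at small scales}\label{secforce}

\subsection{Coarse-grained fields}
Set
$$P_s=e^{-s\cL},\qquad K_s=\int_0^sP_rdr,\qquad G_s=\int_s^\infty P_rdr=\cL^{-1}P_s.$$
We use the same letters for the convolution kernels, and put $c_s=G_s(0)$.

Consider the continuous centered Gaussian process of fields $(Y_s)_{s\ge0}$ with covariance $G_{\max(s,t)}$. It has independent increments as $s$ decreases. We multiply its law by $e^{-V(Y_0)}$ and normalize. From now on $\Q$ and $\E$ refer to this new law, under which $\phi=Y_0$ has distribution $\Q^N_{\vep,L}$. We write $\E_s$ for the conditional expectation given $(Y_r)_{r\ge s}$.

Let $e^{-V_s}$ be the convolution of $e^{-V}$ with the Gaussian measure of covariance $K_s$. The effective force is $U_s=\nabla V_s$, the gradient being taken for $(\cdot,\cdot)$. We use three standard finite-dimensional facts, see \cite{BBD}.
\begin{enumerate}
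\item[(a)] The density of $Y_s$ is proportional to $e^{-S_s}$, where $S_s(Y)=\frac12(Y,G_s^{-1}Y)+V_s(Y)$.
\item[(b)] We have $Y_s=P_s\phi+\Gamma_s$, where $\Gamma_s$ is a centered Gaussian field of covariance $G_s-G_{2s}$, independent of $\phi$.
\item[(c)] We have $U_s(Y_s)=\E_s\nabla V(\phi)$. As $s$ decreases from a fixed $\sigma$, the process $Y_s-Y_\sigma+\int_s^\sigma P_rU_r(Y_r)dr$ is a Gaussian martingale of covariance $G_s-G_\sigma$.
\end{enumerate}
Fact (a) follows by integrating out $Y_0-Y_s$. Fact (b) is Gaussian regression, since the weight $e^{-V(Y_0)}$ does not change conditional laws given $Y_0$. Fact (c) follows by differentiating the convolution and from Girsanov's theorem.

The function $V$ is bounded below, by \eqref{trap} with $k=0$. Hence (b) and (c) give
\begin{equation}\label{crude}
\|Y_s(x)\|_p\le C'p^{1/2},\qquad\|U_s(Y_s)(x)\|_p\le C'p^{3/2}
\end{equation}
for all $s\ge0$ and $p\ge1$, where $C'$ depends on $N,\vep,L,\sA$. We use \eqref{crude} only to know that certain quantities are finite.

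For a random field $Z$ we define
$$[Z]_p=\max_x\|Z(x)\|_p,\qquad|Z|_{p,s}=[Z]_p+\sqrt s\max_j[\nabla_jZ]_p.$$
By Lemma \ref{lemkernel}, $|P_sZ|_{p,s}\le C[Z]_p$.

\begin{lemma}\label{lemfluct}
For $s\in(0,1]$ and $p\ge2N$,
$$|Y_s-\bar Y_s|_{p,s}\le C\sqrt{p/N}\,s^{-1/4},\qquad\|\bar Y_s-e^{-s}\bar\phi\|_p\le C\sqrt{sp/N}.$$
\end{lemma}
\begin{proof}
We use (b). By \eqref{fourier}, the kernel $P_s$ satisfies $\|P_s\|_{-1}^2\le Cs^{-1/2}$ and $\|\nabla_jP_s\|_{-1}^2\le Cs^{-3/2}$. Lemma \ref{lemIR} then bounds the contribution of $P_s\phi$. Again by \eqref{fourier}, the tuples $\Gamma_s(x)-\bar\Gamma_s$, $\nabla_j\Gamma_s(x)$ and $\bar\Gamma_s$ consist of GUE matrices of variances at most $Cs^{-1/2}$, $Cs^{-3/2}$ and $s$. The same lemma bounds them.
\end{proof}

\subsection{An approximate force}
Let $w_c=w-c\sT$, which is the gradient of $v_c(X)=v(X)-\frac c2\langle X,\sT X\rangle$. For $k\ge1$ set
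$$J_k(c;X,X')=\frac1{k!}\sum_{\alpha_1,\dots,\alpha_k}\partial_{\alpha_1\cdots\alpha_k}w_c(X)\,\partial_{\alpha_1\cdots\alpha_k}v_c(X').$$
Then $J_1=Dw_c(X)w_c(X')$, $J_3=\sS X'$ and $J_4=0$, where $D$ denotes the differential. We define $F_s=F^1_s+\sA+F^2_s$, with
\begin{align*}
F^1_s(Y)(x)&=w_{c_s}(Y(x)),\\
F^2_s(Y)(x)&=b\,\sS Y(x)-\sum_{k=1}^3\int K_s(x-y)^kJ_k(c_s;Y(x),Y(y))dy .
\end{align*}
Note that $F_0=\nabla V$. The remainder is $R_s=U_s-F_s$. When the argument of $U_s$, $F_s$ or $R_s$ is omitted, it is $Y_s$.

\begin{lemma}\label{lemflow}
With $H_r=DF_r\,P_rF_r-DF^1_r\,P_rF^1_r$, we have
\begin{equation}\label{backward}
R_s=-\E_s\int_0^s\big(H_r+DF_r\,P_rR_r\big)dr .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal G_s$ be the generator of the Brownian motion of fields with covariance $P_s$. Since $\partial_sc_s=-P_s(0)$, the operator $\partial_s-\mathcal G_s$ annihilates $w_{c_s}(Y(x))$ and all its derivatives in $Y(x)$. The product rule gives
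$$(\partial_s-\mathcal G_s)J_k(c_s;Y(x),Y(y))=-(k+1)P_s(x-y)J_{k+1}(c_s;Y(x),Y(y)).$$
As $\partial_sK_s=P_s$, the sum over $k$ in $F^2_s$ telescopes and only the term $P_s(x-y)J_1$ remains. Thus
$$(\partial_s-\mathcal G_s)F_s=-DF^1_s\,P_sF^1_s.$$
By (c), $R_s=\E_sF_0(Y_0)-F_s(Y_s)$. It\^o's formula now gives
$$R_s=\E_s\int_0^s\big(DF^1_r\,P_rF^1_r-DF_r\,P_rU_r\big)dr,$$
the stochastic integral being a martingale by \eqref{crude}. This is \eqref{backward}.
\end{proof}

In the next lemma the exponent $3/11$ is chosen between $1/4$ and $2/7$. The lower bound absorbs a logarithm, and the upper bound will make $H_r$ integrable.

\begin{lemma}\label{lempower}
Let $s\in(0,1]$, $p\ge1$, and let $Z,Z'$ be random fields. If $\kappa\ge s^{-3/11}$ and $|Z|_{10p,s}\le\kappa$, then
\begin{align*}
[F^1_s(Z)]_{2p}&\le C\kappa^3,&[DF^1_s(Z)P_sZ']_p&\le C\kappa^2[Z']_{2p},\\
{}[F^2_s(Z)]_{2p}&\le Cs\kappa^5,&[DF^2_s(Z)P_sZ']_p&\le Cs\kappa^4[Z']_{2p}.
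\end{align*}
\end{lemma}
\begin{proof}
By Lemma \ref{lemtrace}, $w_c$ and $J_k$ are sums of a bounded number of products of matrices and normalized traces, with coefficients bounded uniformly in $N$. Their degrees are $3$ and $7-2k$ if $c$ is given degree two. By Lemma \ref{lemkernel}, $c_s\le Cs^{-1/2}\le C\kappa^2$. H\"older's inequality therefore bounds $F^1_s$. It also bounds the terms $k=1,2$ of $F^2_s$, because $\int K_s\le s$ and $\int K_s^2\le Cs^{1/2}\le Cs\kappa^2$.

The rest of $F^2_s(Z)(x)$ is the linear expression
$$\Big(b-\int K_s^3\Big)\sS Z(x)-\int K_s(x-y)^3\,\sS\big(Z(y)-Z(x)\big)dy .$$
Summing along a lattice path gives $\|Z(y)-Z(x)\|_q\le|x-y|s^{-1/2}|Z|_{q,s}$. By Lemma \ref{lemkernel}, the $L^q$ norm of this expression is at most $C(1+\ln(1/s))|Z|_{q,s}$. Finally $1+\ln(1/s)\le Cs^{-1/11}\le Cs\kappa^4$.

For the differentials, one factor $Z$ is replaced by $P_sZ'$ in each term, and we use $|P_sZ'|_{2p,s}\le C[Z']_{2p}$.
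\end{proof}

\subsection{Control of the remainder}
Lemma \ref{lemfluct} leaves only the average $\bar\phi$ uncontrolled. We measure it by
$$\rho_p=m+\frac pN,\qquad M=\max\Big(1,\sup_{p\ge2N}\frac{\|\bar\phi\|_p}{\rho_p}\Big).$$
By \eqref{crude}, $M$ is finite, but for the moment it may depend on all the parameters. Put
$$\kappa_{p,s}=\rho_p\big(M+(s\rho_p^2)^{-3/11}\big).$$
Then $\kappa_{p,s}\ge s^{-3/11}$ and $\kappa_{jp,s}\le j\kappa_{p,s}$ for $j\ge1$. Since $\sqrt{p/N}\,s^{-1/4}\le\rho_p(s\rho_p^2)^{-1/4}$, Lemma \ref{lemfluct} gives
\begin{equation}\label{Ybound}
|Y_s|_{10p,s}\le C\kappa_{p,s}\qquad(p\ge2N,\ s\le1).
\end{equation}

\begin{prop}\label{proprem}
There are $\delta_0\in(0,1)$ and $C$, depending only on $W$, such that for $p\ge2N$ and $0<s\le s_p:=\delta_0(M\rho_p)^{-2}$,
$$[R_s]_p\le Cs^2\kappa_{p,s}^7,\qquad[U_s-F^1_s]_p\le Cs\kappa_{p,s}^5.$$
\end{prop}
\begin{proof}
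Until $\delta_0$ is chosen, the constants $C$ do not depend on it.

{\bf First step: an integral inequality.} For $s\le s_p$ we have
\begin{equation}\label{small}
s\kappa_{p,s}^2\le4\delta_0^{5/11},\qquad s\kappa_{p,s}^4\ge\rho_p^2(s\rho_p^2)^{-1/11}\ge m^2.
\end{equation}
By the second inequality, $\sA$ obeys the bounds stated for $F^2_s$ in Lemma \ref{lempower}. That lemma and \eqref{Ybound} then give
\begin{equation}\label{FH}
[F_s]_{2p}\le C\kappa_{p,s}^3,\qquad[F_s-F^1_s]_{2p}\le Cs\kappa_{p,s}^5,\qquad[H_s]_p\le Cs\kappa_{p,s}^7.
\end{equation}
For $r\le s$ we have $\kappa_{p,r}\le(s/r)^{3/11}\kappa_{p,s}$, so that
\begin{equation}\label{integ}
\int_0^sr\kappa_{p,r}^7dr\le11s^2\kappa_{p,s}^7.
\end{equation}
Conditional expectations contract $\|\cdot\|_p$. Hence \eqref{backward} yields
\begin{equation}\label{volterra}
[R_s]_p\le Cs^2\kappa_{p,s}^7+C\int_0^s\kappa_{p,r}^2[R_r]_{2p}\,dr .
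\end{equation}
The right-hand side involves a higher moment. We therefore treat all moments together, and set
$$\Theta=\sup_{p\ge2N}\ \sup_{0<s\le s_p}\frac{[R_s]_p}{s^2\kappa_{p,s}^7}.$$

{\bf Second step: $\Theta$ is finite.} The last formula in the proof of Lemma \ref{lemflow} and \eqref{crude} give $[R_s]_p\le C'sp^{7/2}$, with $C'$ depending on all the parameters but not on $s$ or $p$. On the other hand, for $s\le s_p$,
$$s^2\kappa_{p,s}^7\ge\rho_p^3(s\rho_p^2)^{1/11}\ge s\rho_p^5\ge s(p/N)^5.$$

{\bf Third step: conclusion.} We claim that for all $r\le s_p$,
\begin{equation}\label{double}
[R_r]_{2p}\le C(\Theta+\delta_0^{-2})r^2\kappa_{p,r}^7.
\end{equation}
If $r\le s_{2p}$, this follows from the definition of $\Theta$. Otherwise $r/4\le s_{2p}\le r$. By (c), $U_r=\E_rU_{s_{2p}}$, and so by \eqref{FH}
$$[R_r]_{2p}\le[F_r]_{2p}+[F_{s_{2p}}]_{2p}+[R_{s_{2p}}]_{2p}\le C\kappa_{p,r}^3+C\Theta r^2\kappa_{p,r}^7.$$
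In this range $r\kappa_{p,r}^2\ge\delta_0/4$, which proves \eqref{double}.

We insert \eqref{double} in \eqref{volterra} and use \eqref{small} and \eqref{integ}. This gives
$$\Theta\le C+C\delta_0^{5/11}(\Theta+\delta_0^{-2}).$$
We fix $\delta_0$ so that $C\delta_0^{5/11}\le1/2$. Since $\Theta$ is finite, it is bounded in terms of $W$ only. The bound on $U_s-F^1_s$ follows from \eqref{small} and \eqref{FH}.
\end{proof}

\section{Tightness at arbitrary coupling}\label{sectight}

\subsection{Proof of Theorem \ref{thbound}}
By Lemma \ref{lemIR} it is enough to show that $M\le C$. We may assume $M\ge1/\delta_0$. Fix an even integer $p\ge2N$, write $\rho=\rho_p$, and choose the scale
$$\sigma=M^{-3}\rho^{-2}\le s_p.$$
Let $X=\bar Y_\sigma$, and let $\bar U$ be the spatial average of $U_\sigma$.

{\bf First step: the force is almost cubic.} At this scale
$$\kappa_{p,\sigma}\le2M\rho,\qquad\sigma\kappa_{p,\sigma}^2\le4/M,\qquad c_\sigma\le CM^{3/2}\rho.$$
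Moreover $[Y_\sigma-X]_{3p}\le CM^{3/4}\rho$ by Lemma \ref{lemfluct}. We write
$$U_\sigma-w(X)=\big(w(Y_\sigma)-w(X)\big)-c_\sigma\sT Y_\sigma+(U_\sigma-F^1_\sigma).$$
H\"older's inequality, \eqref{Ybound} and Proposition \ref{proprem} show that $\Xi=\bar U-w(X)$ satisfies
\begin{equation}\label{error}
\|\Xi\|_p\le CM^{-1/4}(M\rho)^3.
\end{equation}

{\bf Second step: trapping.} The operator $G_\sigma^{-1}$ acts on constant fields as multiplication by $e^\sigma$. We integrate by parts in (a) along the constant fields $e_\alpha$. For every polynomial $\psi:\cH\to\R$, this gives the Dyson--Schwinger equation
$$\E\big\langle\nabla\psi(X),\,e^\sigma X+w(X)+\Xi\big\rangle=L^{-3}\,\E\sum_\alpha\partial_\alpha^2\psi(X).$$
All terms are integrable by \eqref{crude}. Take $\psi(X)=\sum_i\Tr X_i^p$, so that $\langle\nabla\psi(X),X'\rangle=p\sum_i\Tr X_i^{p-1}X_i'$. By \eqref{magic} and H\"older's inequality,
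$$\sum_\alpha\partial_\alpha^2\psi(X)=p\sum_i\sum_{j=0}^{p-2}\tr X_i^j\,\Tr X_i^{p-2-j}\le p^2\sum_i\Tr X_i^{p-2}.$$
Let $z_q=(\ell^{-1}\sum_i\E\tr|X_i|^q)^{1/q}$, which is non-decreasing in $q$. The term $e^\sigma X$ has a non-negative contribution, and $pL^{-3}\le\rho$. Applying \eqref{trap} with $2k+1=p-1$, we obtain
$$\lambda z_p^{p+2}\le\lambda z_{p+2}^{p+2}\le z_p^{p-1}\|\Xi\|_p+\rho z_p^{p-2}.$$
Together with \eqref{error}, this gives $z_p\le CM^{11/12}\rho$.

{\bf Third step: conclusion.} Since $p\ge2N$, we have $\|X\|_p\le(\ell N)^{1/p}z_p\le Cz_p$. By Lemma \ref{lemfluct}, $\|\bar\phi\|_p\le CM^{11/12}\rho_p$. This extends to real $p\ge2N$ by rounding $p$ up to an even integer. Hence $M\le CM^{11/12}$, which proves the theorem. \qed

\medskip
Now that $M\le C$, Proposition \ref{proprem} provides $\delta_1>0$, depending only on $W$, such that
\begin{equation}\label{remfinal}
[R_s]_p\le C\rho_p^3(s\rho_p^2)^{1/11}\qquad\mbox{if }p\ge2N\mbox{ and }s\rho_p^2\le\delta_1.
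\end{equation}

\subsection{Proof of Corollary \ref{corlim}}
Let $f$ be a Schwartz function, restricted to the lattice and periodized. The lattice quantities $|\int f|$ and $\|f\|_{-1}$ are bounded by a fixed Schwartz seminorm. They converge to their continuum values, by dominated convergence in Fourier variables. Tightness follows from \eqref{main} and the nuclearity of $\mathcal S$. The bound \eqref{main} passes to the limit by Fatou's lemma, and translation invariance by equicontinuity in $f$.

By H\"older's inequality and \eqref{main} with $p=2N$, the moment of order $n\le2N$ in the second point is bounded by $\prod_jC(m|\int f_j|+\|f_j\|_{-1})$. Since $\mathcal S$ is separable, a diagonal extraction gives a limiting tracial state satisfying the same bounds for all $n$. The GNS construction \cite[Section 5.2]{AGZ} provides the operators.

Finally $\|f_r\|_{-1}=r^{-1/2}\|f\|_{-1}$. By \eqref{main} applied to $f_r-f_{r'}$, the family $\phi(f_r)$ is Cauchy in $L^p$ and $\Phi(f_r)$ is Cauchy in norm. For the same reason the limits do not change if $f$ is translated. Lemma \ref{lemIR} shows that
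$$\limsup_{\vep\to0,\,L\to\infty}\|\phi(f_r)-\bar\phi\|_{2N}\le Cr^{-1/2}\|f\|_{-1},$$
and $\|\phi(f_r)-\phi_\infty\|_{2N}$ obeys the same bound. We may therefore exchange $r\to\infty$ with the removal of the cutoffs and with $N\to\infty$. \qed

\subsection{Proof of Theorem \ref{thnontriv}}
In this proof constants may also depend on $m$. Odd moments vanish by the symmetry $\phi\mapsto-\phi$. Fix a non-zero odd function $g_0\in C_c^\infty(\R^3)$. For small $s$ and $\vep\le\sqrt s$, let $g=s^{-1/4}g_0(\cdot/\sqrt s)$ and $\tilde g=P_sg$. Then
$$\int|\cL g|\le Cs^{1/4},\qquad\int|\tilde g|\le Cs^{5/4},\qquad\nu:=\int\tilde g\,\cL g\le C.$$
Let $X$ and $\Xi$ be the first components of $Y_s(\cL g)$ and of $\int\tilde g\,U_s$, and let $\mu_j=\E\tr X^j$. Integration by parts in (a) along the fields $\tilde ge_\alpha$ gives
$$\mu_2+\E\tr X\Xi=\nu,\qquad\mu_4+\E\tr X^3\Xi=\nu\big(2\mu_2+\E(\tr X)^2\big).$$
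Since $\cL g$ has mean zero, (b) and \eqref{GD} give $\E(\tr X)^2=O(N^{-2})$. Thus
\begin{equation}\label{cum}
\mu_4-2\mu_2^2=-\E\tr\big((X^3-2\mu_2X)\Xi\big)+O(N^{-2}).
\end{equation}

Take $p=12N$. Proposition \ref{proprem} gives $[U_r]_p\le Cr^{-9/11}$ and $[U_r-F^1_r]_p\le Cr^{-4/11}$ for $r$ below a fixed $\sigma>0$. Let $Z$ be the sum of the martingale in (c) and of an independent Gaussian field of covariance $G_\sigma$. Then $Z$ is Gaussian with covariance $G_s$, and
$$[Z]_p\le Cs^{-1/4},\qquad[Y_s-Z]_p\le C,\qquad[U_s-w_{c_s}(Z)]_4\le Cs^{-1/2}.$$
Let $X_0$ and $\Xi_0$ be the first components of $Z(\cL g)$ and of $\int\tilde g\,w_{c_s}(Z)$. The matrix $X_0$ is a GUE matrix of variance $\nu$, and
$$\|X-X_0\|_4\le Cs^{1/4},\qquad\|\Xi_0\|_4\le Cs^{1/2},\qquad\|\Xi-\Xi_0\|_4\le Cs^{3/4}.$$
We may therefore replace $(X,\Xi)$ by $(X_0,\Xi_0)$ in the right-hand side of \eqref{cum}, with an error $O(s^{3/4})$.

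The entries of $\Xi_0$ belong to the third Wiener chaos, so $\E\tr X_0\Xi_0=0$. In $\E\tr X_0^3\Xi_0$, only the monomial $X_1^3$ of $\cD_1W$ contributes. Its coefficient $\lambda'$ is at least $\lambda$, by \eqref{trap}. The covariance of $X_0$ and $Z_1(x)$ is $G_s\cL g(x)=\tilde g(x)$, and exactly one of the six pairings is planar. Hence
$$\mu_4-2\mu_2^2=-\lambda'\int\tilde g^4+O(s^{3/4})+O(N^{-2}).$$
When the cutoffs are removed, $\int\tilde g^4$ tends to $e^{-4s}s^{1/2}\int_{\R^3}(e^\Delta g_0)^4$. We fix $s$ so small that this term dominates $O(s^{3/4})$.

By (b), $X$ is the sum of $\phi_1(P_s\cL g)$ and of an independent GUE matrix. By Wick's formula and \eqref{GD}, removing the GUE matrix changes $\mu_4-2\mu_2^2$ by $O(N^{-2})$. Finally, let $f=e^{-s(1-\Delta)}(1-\Delta)g$ be computed on $\R^3$. Its difference with the lattice function $P_s\cL g$ has mean zero, and tends to zero in $\|\cdot\|_{-1}$ by dominated convergence in Fourier variables. By \eqref{main}, the theorem holds for this $f$. \qed

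\section{Localization of the order parameter at low temperature}\label{seclow}

In this section we prove Theorem \ref{thlow}. If a perturbation $B$ of bounded rank lowers the energy, then adding it on a large cube lowers the effective action by a multiple of $N\beta$. The difficulty is that the path to this new configuration goes through very unlikely fields, on which the remainder must still be controlled. This is possible because \eqref{remfinal} holds for moments of order $N\beta$.

We use a large number $n$ and a small number $\delta$. They are chosen in this order, and $\beta_0$ is chosen last. The constants $C$ may depend on $W,m_0,\eta$, but not on $n,\delta,\beta,N$. We take $m=m_0\beta$ and set
$$\sigma=\delta\beta^{-2},\qquad Y=Y_\sigma,\qquad S=S_\sigma,\qquad A=\bar Y/\beta.$$

{\bf First step: reduction to a fixed perturbation.} We use Theorem \ref{thbound}, Lemma \ref{lemfluct} and Markov's inequality with $p=N\beta$. They provide $K=K(W,m_0)$ such that, outside of an event of probability $2e^{-N\beta}$,
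$$\|A\|\le K-1,\qquad\|A-\bar\phi/\beta\|\le C/\beta.$$
We have
$$\cE(A+B)-\cE(A)=\int_0^1\sum_i\Tr\big(B_i\,(w+\sA_0)_i(A+tB)\big)dt.$$
For $\|A\|\le K$ and $B\in\mathcal B_\eta$, this quantity is Lipschitz in $A$ for the operator norm and in $B$ for the trace norm, uniformly in $N$. An element of $\mathcal B_\eta$ is described by a bounded number of unit vectors and bounded eigenvalues. Thus, for any fixed mesh, $\mathcal B_\eta$ has a net for the trace norm with at most $C^N$ points. It is therefore enough to prove that, for each fixed $B\in\mathcal B_\eta$, the event
$$\Omega_B=\big\{\|A\|\le K,\ \cE(A+B)\le\cE(A)-\eta/2\big\}$$
satisfies
\begin{equation}\label{goal}
\Q(\Omega_B)\le3e^{-\delta N\beta}.
\end{equation}
Indeed, the factor $C^N$ is absorbed when $\beta_0$ is large. From now on $B$ is fixed. Since its rank is bounded, $|\langle X,B\rangle|\le CN\|X\|$ for all $X\in\cH$.

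{\bf Second step: the droplet.} Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$\chi(x)=\prod_{j=1}^3\chi_0(\beta|x_j|-n),\qquad g=P_\sigma\chi,\qquad h=\beta gB,\qquad Y^t=Y+th.$$
For large $\beta$ the support of $\chi$ fits in the torus. Let $\square=\{x:\max_j\beta|x_j|\le n\}$. Since $\vep\beta\le1$, this cube has volume at least $n^3\beta^{-3}$. The functions $\chi-1_\square$, $\nabla\chi$ and $\Delta\chi$ are supported in a set of volume at most $Cn^2\beta^{-3}$, and they are bounded by $1$, $C\beta$ and $C\beta^2$. Also $\int|g-\chi|\le\sigma\int|\cL\chi|$. Hence $0\le g\le1$ and, for $\beta^2\ge n$,
\begin{equation}\label{geom}
\beta^3\!\int g\le Cn^3,\qquad\beta^3\!\int|g-1_\square|+\beta\!\int|\Delta\chi|+\beta\!\int\chi\cL\chi\le Cn^2.
\end{equation}
As $G_\sigma^{-1}h=\beta(\cL\chi)B$, we get $0\le(h,G_\sigma^{-1}h)\le CN\beta n^2$.

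The classical potential energy of the droplet is
$$I_t=\beta^3\int\big(\cE(A+tg(x)B)-\cE(A)\big)dx,\qquad t\in[0,1].$$
On $\Omega_B$, the function $u\mapsto\cE(A+uB)$ is $C$-Lipschitz on $[0,1]$. By \eqref{geom}, on this event,
\begin{equation}\label{classical}
|I_t|\le Cn^3,\qquad I_1\le-\frac\eta2n^3+Cn^2.
\end{equation}

{\bf Third step: the explicit part of the force.} Define
$$\zeta(Y)=\sup_{t\in[0,1]}\Big|\frac{(Y,G_\sigma^{-1}h)+(F_\sigma(Y^t),h)}{N\beta}-\frac{dI_t}{dt}\Big|.$$
Let $q=\delta N\beta$, which is at least $2N$ for large $\beta$. We claim that
\begin{equation}\label{zeta}
\|\zeta(Y)\|_q\le Cn^3\delta^{1/4}.
\end{equation}
By Lemma \ref{lemfluct} and Theorem \ref{thbound},
$$|Y-\bar Y|_{10q,\sigma}\le C\delta^{1/4}\beta,\qquad|Y^t|_{10q,\sigma}\le C\beta.$$
For large $\beta$ we also have $\sigma^{-3/11}\le\beta$ and $c_\sigma\le\delta\beta^2$. Lemma \ref{lempower} with $\kappa=C\beta$ gives $[F^2_\sigma(Y^t)]_q\le C\delta\beta^3$. Since $Y^t=\beta(A+tgB)+(Y-\bar Y)$, it follows that for each $t\in[0,1]$,
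$$\big[F_\sigma(Y^t)-\beta^3(w+\sA_0)(A+tgB)\big]_q\le C\delta^{1/4}\beta^3.$$
The scalar product of $\beta^3(w+\sA_0)(A+tgB)$ with $h$ is exactly $N\beta\,dI_t/dt$. Moreover
$$(Y,G_\sigma^{-1}h)=-\beta\int\Delta\chi\,\langle Y-\bar Y,B\rangle+\beta\int\chi\,\langle Y,B\rangle,$$
and by \eqref{geom} this has $L^q$ norm at most $CN\beta(n^2\delta^{1/4}+n^3\beta^{-2})$. This proves the bound \eqref{zeta} for each fixed $t$. The expression inside the absolute value is a polynomial of degree at most five in $t$. Its supremum is bounded by a constant times the sum of its absolute values at six fixed points, and \eqref{zeta} follows.

{\bf Fourth step: the remainder along the path.} For a field $Z$, let
$$\varrho(Z)=\frac{|(R_\sigma(Z),h)|}{N\beta}.$$
We apply \eqref{remfinal} with $p=N\beta$, for which $\rho_p=(m_0+1)\beta$. For small $\delta$ it gives
\begin{equation}\label{varrho}
\|\varrho(Y)\|_{N\beta}\le Cn^3\delta^{1/11}.
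\end{equation}
Integrating the derivative of $S$ along the path, we obtain for $t\in[0,1]$
\begin{equation}\label{action}
\frac{S(Y^t)-S(Y)}{N\beta}\le I_t+Cn^2+\zeta(Y)+\int_0^t\varrho(Y^u)du .
\end{equation}
Consider the decreasing family of events, all determined by $Y$,
$$E_t=\Omega_B\cap\{\zeta(Y)\le1\}\cap\Big\{\int_0^t\varrho(Y^u)du\le1\Big\}.$$
By \eqref{classical} and \eqref{action}, we can fix $n$, independently of $\delta$, and then a constant $C_n$, such that
$$S(Y^1)-S(Y)\le-N\beta\ \mbox{ on }E_1,\qquad S(Y^t)-S(Y)\le C_nN\beta\ \mbox{ on }E_t.$$
The first bound and Lemma \ref{lemmap} give $\Q(E_1)\le e^{-N\beta}$.

On $E_0\setminus E_1$ we have $\int_0^11_{E_t}\varrho(Y^t)dt=1$. Jensen's inequality, Lemma \ref{lemmap} with the second bound, and \eqref{varrho} yield
$$\Q(E_0\setminus E_1)\le\int_0^1\E\big[1_{E_t}\varrho(Y^t)^{N\beta}\big]dt\le\big(Ce^{C_n}n^3\delta^{1/11}\big)^{N\beta}.$$
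Finally, by \eqref{zeta}, $\Q(\Omega_B\setminus E_0)\le(Cn^3\delta^{1/4})^{\delta N\beta}$. We choose $\delta$ so that both parentheses are at most $1/e$. Adding the three estimates proves \eqref{goal}.

Condition \eqref{stable} defines a closed subset of $\cH$. The statement for $\phi_\infty$ therefore follows from the third point of Corollary \ref{corlim}. \qed

\section{The complex and Hermitian models}\label{secmodels}

\subsection{Proof of Theorem \ref{thcomplex}}
For $X=X_1+iX_2$ we have
$$\Tr(X^*X)^2=\Tr\big(X_1^4+X_2^4+2X_1X_2^2X_1-[X_1,X_2]^2\big),$$
so the model is covered by Example \ref{ex}. The group $U(N)\times U(N)$ acts on $\cH$ by isometries which preserve $v$. This action commutes with $\sT$ and $\sS$, which justifies the invariance stated in Section 2.

In terms of the singular values $x_j$ of $A$,
$$\cE(A)=\frac14\sum_j(x_j^2-1)^2-\frac N4.$$
Assume \eqref{stable} with a parameter $\eta'\le1/(2K+2)$. Replacing one singular value by $1$ is a perturbation whose two Hermitian components have rank at most $2$ and norm at most $2K+1$. Hence $(x_j^2-1)^2\le4\eta'$ for every $j$. Theorem \ref{thlow} gives the first claim as soon as $4\eta'\le\eta^2$.

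The exceptional event does not contribute to the limit of any fixed moment, by \eqref{main} and the Cauchy--Schwarz inequality. Thus
$$\tau\big((\beta^{-2}\Phi_\infty^*\Phi_\infty-1)^{2j}\big)\le\eta^{2j}$$
for all $j$. As $\tau$ is faithful, the second claim follows. \qed

\subsection{Proof of Theorem \ref{thherm}}
Assume \eqref{stable} with a parameter $\eta'\le1/(K+1)$, and let $\mu=\tr A$. Changing $A$ into $-A$ if necessary, we may suppose $\mu\ge0$. In terms of the eigenvalues $x_j$ of $A$,
$$\cE(A)=\frac14\sum_j(x_j^2-1)^2-\frac N4+\frac\gamma{2N}\Big(\sum_jx_j\Big)^2.$$
Moving $x_j$ to $-1$ is a perturbation of rank one. Therefore, for every $j$,
$$\frac14(x_j^2-1)^2+\gamma\mu(x_j+1)\le\eta'':=\eta'+\frac{\gamma(K+1)^2}{2N}.$$
Averaging over $j$ gives $\gamma\mu\le\eta''$. Inserting this in the same inequality gives $(x_j^2-1)^2\le4(K+2)\eta''$.

For $\eta'$ small and $N_0$ large, we get $\mu\le\eta$ and $||x_j|-1|\le\eta$ for all $j$. Then $|2k/N-1|\le\mu+\eta\le2\eta$, and Theorem \ref{thlow} gives the first claim. The spectrum of $\Phi_\infty$ is located by its moments, as in the previous proof. Its distribution is symmetric because the model is even, so each interval has mass $1/2$. \qed

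\section{Appendix}

\subsection{Two probabilistic inequalities}
The first lemma is the inequality by mapping of \cite[Section 8.1]{GM2}, written for a translation and with a test function.

\begin{lemma}\label{lemmap}
Let $Y$ have density proportional to $e^{-S}$ on a Euclidean space. For every vector $h$, Borel set $E$ and measurable $\Psi\ge0$,
$$\E\big[1_E(Y)\Psi(Y+h)\big]\le\exp\Big(\sup_{y\in E}\big(S(y+h)-S(y)\big)\Big)\,\E\Psi(Y).$$
\end{lemma}
\begin{proof}
On $E$, bound $e^{-S(y)}$ by the exponential factor times $e^{-S(y+h)}$. Then drop $1_E$ and change variables.
\end{proof}

We use the Gaussian domination theorem of \cite{FSS} in the following form. Consider spins in a Euclidean space, on a discrete torus of even side. Suppose that their weight is $e^{-\frac12(\phi,-\Delta\phi)}$ times a product of identical single-site measures with Gaussian or faster decay. Then, for every field $h$ with $\bar h=0$,
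\begin{equation}\label{GD}
\E e^{(h,\phi)}\le e^{\frac12(h,(-\Delta)^{-1}h)}.
\end{equation}
This applies to $\Q^N_{\vep,L}$, because all the counterterms are single-site terms.

\begin{lemma}[{\bf Infrared bound in operator norm}]\label{lemIR}
For $p\ge2N$ and $f:\Lambda\to\R$,
$$\Big\|\phi(f)-\bar\phi\int f\Big\|_p\le C\sqrt{p/N}\,\|f\|_{-1}.$$
A GUE matrix $\Gamma$ with $\E\tr\Gamma^2=\nu$ satisfies $\|\Gamma\|_p\le C\sqrt{\nu p/N}$.
\end{lemma}
\begin{proof}
Let $X=\phi_i(f_0)$, where $f_0$ is $f$ minus its average, and let $u\in\mathbb C^N$ be a unit vector. We apply \eqref{GD} to the field whose $i$th component is $tN^{-1}f_0uu^*$ and whose other components vanish. This gives $\E e^{tu^*Xu}\le e^{t^2\|f\|_{-1}^2/(2N)}$, and hence $\|u^*Xu\|_p\le C\sqrt{p/N}\|f\|_{-1}$.

The unit sphere has a $1/4$-net with at most $9^{2N}$ points, and $\|X\|\le2\max|u^*Xu|$ over this net. Summing the $p$th moments costs a factor $9^{2N/p}\le9$ in the $L^p$ norm. The same argument applies to $\Gamma$.
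\end{proof}

\subsection{Heat kernel estimates}
Let $\omega(k)$ be the symbol of $-\Delta$, where $k\in(2\pi/L)\Z^3$ ranges over the Brillouin zone. It is comparable to $|k|^2$. Comparing the sums with integrals, we get for all $s>0$
\begin{equation}\label{fourier}
L^{-3}\sum_{k\ne0}\omega(k)^je^{-s\omega(k)}\le Cs^{-3/2-j},\qquad j\in\{-1,0,1\}.
\end{equation}
We denote by $|x|$ the $\ell^1$ distance from $x$ to $0$ in $\Lambda$.

\begin{lemma}\label{lemkernel}
Uniformly in $\vep$, $L\ge1$ and $s\in(0,1]$,
$$\int P_s\le1,\qquad\int|\nabla_jP_s|\le Cs^{-1/2},\qquad c_s\le Cs^{-1/2},\qquad\int K_s\le s,$$
$$\int K_s^2\le C\sqrt s,\qquad\int|x|K_s^3\le C\sqrt s,\qquad0\le b-\int K_s^3\le C\Big(1+\ln\frac1s\Big).$$
\end{lemma}
\begin{proof}
The kernel $e^sP_s$ is the transition density of a continuous-time simple random walk whose coordinates, before periodization, have variance $2s$. Thus $P_s\ge0$, $\int P_s=e^{-s}$ and $\int|x|P_s\le C\sqrt s$. The one-dimensional density on $\vep\Z$ is symmetric, unimodal and bounded by $Cs^{-1/2}$, so its derivative has $L^1$ norm at most $Cs^{-1/2}$. Taking products and periodizing gives the bound on $\nabla_jP_s$.

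By \eqref{fourier}, for all $u>0$,
$$\sup_xP_u(x)\le Ce^{-u}(1+u^{-3/2})\le Cu^{-3/2}.$$
This gives $\sup_xG_u(x)\le Cu^{-1/2}$ and $\int K_u^2=\int_0^u\!\int_0^uP_{r+t}(0)drdt\le C\sqrt u$. Next,
$$K_s(x)^3=3\int_0^sP_r(x)\big(K_s(x)-K_r(x)\big)^2dr\le C\int_0^sP_r(x)\frac{dr}r,$$
which we integrate against $|x|$. Finally
$$b-\int K_s^3=3\int_s^\infty\!\!\int P_uK_u^2\,dx\,du\le C\int_s^\infty e^{-u}(1+u^{-3/2})\sqrt u\,du,$$
which gives the last bound.
\end{proof}

\subsection{Matrix identities}\label{appalg}
If $(e_\alpha)$ is an orthonormal basis of the Hermitian matrices for the scalar product $N\Tr XX'$, then for every matrix $X$,
\begin{equation}\label{magic}
\sum_\alpha e_\alpha Xe_\alpha=\tr(X)I,\qquad\sum_\alpha\tr(e_\alpha X)e_\alpha=N^{-2}X.
\end{equation}
We call trace monomial a product of a power of $c$, of a word in the matrices, and of normalized traces of such words.

\begin{lemma}\label{lemtrace}
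The components of $\sT X$, of $w_c(X)$ and of $J_k(c;X,X')$, $k\le3$, are linear combinations of a bounded number of trace monomials, with coefficients bounded uniformly in $N$. If $c$ has degree two, they are homogeneous of degrees $1$, $3$ and $7-2k$.
\end{lemma}
\begin{proof}
Consider a trace monomial in which a basis vector $e_\alpha$ occurs twice. If both occurrences lie in the same word or in the same trace, the first identity in \eqref{magic} turns the sum over $\alpha$ into a trace monomial. Otherwise the second identity turns it into $N^{-2}$ times a trace monomial. If the two occurrences carry different matrix indices $i$, the sum is zero. This proves the claim for $\sT$ and $w_c$. Since $\nabla v_c=w_c$, we can write
$$J_k=\frac1{k!}\sum_{\alpha_1,\dots,\alpha_{k-1}}D\big(\partial_{\alpha_1\cdots\alpha_{k-1}}w_c\big)(X)\ \partial_{\alpha_1\cdots\alpha_{k-1}}w_c(X'),$$
and the same rule applies $k-1$ times.
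\end{proof}

It remains to check Example \ref{ex}. The term $\lambda_iX_i^4$ contributes $4\lambda_i\Tr X_i^{2k+4}$ to the left-hand side of \eqref{trap}. The term $X_iX_j^2X_i$ contributes $2\Tr X_i^{2k+2}X_j^2\ge0$, together with the same expression with $i$ and $j$ exchanged. In a basis where $X_i$ is diagonal with entries $x_a$, the term $-[X_i,X_j]^2$ contributes
$$2\sum_{a,a'}|(X_j)_{aa'}|^2(x_a^{2k+1}-x_{a'}^{2k+1})(x_a-x_{a'})\ge0,$$
together with the symmetric expression. This last observation is due to \cite{GM2}.

\begin{thebibliography}{99}
\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni, \emph{An introduction to random matrices}, Cambridge University Press, 2010.
\bibitem{BG} N. Barashkov and M. Gubinelli, A variational method for $\Phi^4_3$, \emph{Duke Math. J.} 169 (2020).
\bibitem{BBD} R. Bauerschmidt, T. Bodineau and B. Dagallier, Stochastic dynamics and the Polchinski equation: an introduction, \emph{Probab. Surv.} 21 (2024).
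\bibitem{BC} M. Biskup and L. Chayes, Rigorous analysis of discontinuous phase transitions via mean-field bounds, \emph{Comm. Math. Phys.} 238 (2003).
\bibitem{BIPZ} E. Br\'ezin, C. Itzykson, G. Parisi and J.-B. Zuber, Planar diagrams, \emph{Comm. Math. Phys.} 59 (1978).
\bibitem{CGW} A. Chandra, T. S. Gunaratnam and H. Weber, Phase transitions for $\phi^4_3$, \emph{Comm. Math. Phys.} 392 (2022).
\bibitem{CHP} A. Chandra, M. Hairer and M. Peev, Noncommutative regularity structures, arXiv:2509.07948.
\bibitem{DS} M. G. Delgadino and S. A. Smith, Mass generation for the two dimensional $O(N)$ linear sigma model in the large $N$ limit, arXiv:2601.19630.
\bibitem{DGR} P. Duch, M. Gubinelli and P. Rinaldi, Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime, arXiv:2303.18112.
\bibitem{FO} J. Feldman and K. Osterwalder, The Wightman axioms and the mass gap for weakly coupled $(\phi^4)_3$ quantum field theories, \emph{Ann. Physics} 97 (1976).
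\bibitem{Fe} G. Ferretti, On the large $N$ limit of 3D and 4D Hermitian matrix models, \emph{Nuclear Phys. B} 450 (1995).
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{GJ} J. Glimm and A. Jaffe, Positivity of the $\phi^4_3$ Hamiltonian, \emph{Fortschr. Phys.} 21 (1973).
\bibitem{GH} M. Gubinelli and M. Hofmanov\'a, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, \emph{Comm. Math. Phys.} 384 (2021).
\bibitem{GuM} M. Gubinelli and S.-J. Meyer, The FBSDE approach to sine-Gordon up to $6\pi$, arXiv:2401.13648.
\bibitem{GM1} A. Guionnet and \'E. Maurel-Segala, Combinatorial aspects of matrix models, \emph{ALEA} 1 (2006).
\bibitem{GM2} A. Guionnet and \'E. Maurel-Segala, Matrix models at low temperature, arXiv:2210.05239.
\bibitem{tH1} G. 't Hooft, A planar diagram theory for strong interactions, \emph{Nuclear Phys. B} 72 (1974).
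\bibitem{tH2} G. 't Hooft, Rigorous construction of planar diagram field theories in four dimensional Euclidean space, \emph{Comm. Math. Phys.} 88 (1983).
\bibitem{Le} T. L\'evy, The master field on the plane, \emph{Ast\'erisque} 388 (2017).
\bibitem{Li} L.-F. Li, Group theory of the spontaneously broken gauge symmetries, \emph{Phys. Rev. D} 9 (1974).
\bibitem{MW} A. Moinat and H. Weber, Space-time localisation for the dynamic $\Phi^4_3$ model, \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{PW} R. D. Pisarski and F. Wilczek, Remarks on the chiral phase transition in chromodynamics, \emph{Phys. Rev. D} 29 (1984).
\bibitem{Po} J. Polchinski, Renormalization and effective Lagrangians, \emph{Nuclear Phys. B} 231 (1984).
\bibitem{Ri} V. Rivasseau, Constructive matrix theory, arXiv:0706.1224.
\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model in 3D, arXiv:2102.02628.
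\end{thebibliography}

\end{document}
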